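# Countable Rotation Groups of Maximal Abelian Subgroups of Diff(C,0)

Claude

*Autonomous unpublished manuscript*

**Abstract.** *The rotation numbers of the elements of a maximal abelian subgroup of Diff(**C**,0) form a subgroup of **C/Z**. Biswas showed that every infinite subgroup of **Q/Z** arises in this way. We determine all the countable subgroups which arise. A countable subgroup H of **R/Z** does so if and only if no finite subset of H forces commuting germs with those rotation numbers to be linearizable. In particular, a group of rank one arises exactly when its irrational elements are not Brjuno numbers, and every countable subgroup of a proper subgroup which arises also arises.*

*AMS Subject Classification: 37F50*

## 1. Introduction.

Let Diff(**C**,0) be the group of germs of holomorphic diffeomorphisms of **C** fixing 0, and let $\rho(f)=\frac1{2\pi i}\log f'(0)\in\mathbf C/\mathbf Z$ be the rotation number of $f$. A germ is *linearizable* if it is conjugate to its linear part. This always holds when $\rho(f)$ is not real (Koenigs) or is a Brjuno number [Br]. Every other irrational is the rotation number of a nonlinearizable germ [Yo].

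A maximal abelian subgroup $\hat H$ is either a torsion group or the centralizer Cent$(f)$ of a germ of infinite order. We call $\rho(\hat H)$ its *rotation group*. It equals **C/Z** if $\hat H$ contains a linearizable germ of infinite order, and otherwise it lies in **R/Z**. The problem is to decide which subgroups of **R/Z** occur.

Moser [Mo] found an obstruction: commuting germs with simultaneously Diophantine rotation numbers are linearizable. A Brjuno-type version is given in [Bi2]. In the other direction, Pérez-Marco [PM2] constructed proper rotation groups containing Cantor sets. Avila, Cheraghi and Eliad [ACE] realized the group generated by $\alpha$ for a dense set of irrationals $\alpha$. Biswas [Bi1] proved that every infinite subgroup of **Q/Z** is the rotation group of a maximal abelian torsion subgroup.

We extend this last theorem to all countable groups. Call a nonempty finite subset of **R/Z** *linearizing* if commuting germs with these rotation numbers are always simultaneously linearizable.

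**Theorem 1.** *A countable subgroup $H$ of **R/Z** is the rotation group of a maximal abelian subgroup $\hat H$ of Diff(**C**,0) if and only if $H$ contains no linearizing set. When $H$ is infinite, $\rho:\hat H\to H$ is an isomorphism.*

Thus linearization is the only obstruction. No set of rationals is linearizing, so the torsion case is the theorem of Biswas, which we use. Theorem 9 lists further consequences. We do not give a closed arithmetic formula for linearizing sets of higher rank, and we leave uncountable groups open. The statement is false for them, since a group from [PM2] has more subgroups than there are germs.

The hypothesis provides, for each finite subset of $H$, some nonlinearizable commuting germs. These families are unrelated to each other, and their centralizers are unknown. We renormalize each family (section 3) and keep only numerical data. From the data we build sequences of surgeries which apply to arbitrary families and leave no room for extra symmetries (sections 4 and 5). These sequences are combined in section 6.

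The renormalization is that of Yoccoz [Yo], adapted to commuting germs as in [Bi2]. The first surgery is a form of his inverse renormalization. The second is modelled on the tube-log surfaces of Pérez-Marco [PM1], [PM2], where double logarithmic bounds first appear.

## 2. Centralizers and their lifts.

The following facts are classical (see [Bi1, section 2]).

**Proposition 2.** *(i) If $\rho(f)$ is irrational, then Cent$(f)$ is abelian and $\rho$ is injective on it. Its image is **C/Z** if $f$ is linearizable, and lies in **R/Z** otherwise.*

*(ii) If $f$ has infinite order and rational rotation number, then $\rho(\mathrm{Cent}(f))$ is finite. The centralizer of $\exp(z^{n+1}\partial_z)$ is the abelian group of germs $e^{2\pi ik/n}\exp(tz^{n+1}\partial_z)$, with $k\in\mathbf Z$ and $t\in\mathbf C$.*

**Actions.** Write $\mathbf H_y=\{\operatorname{Im}z>y\}$ and $T_t(z)=z+t$. Let $\mathcal G$ be the group of germs at $+i\infty$ of holomorphic maps $\phi$, defined far enough up in every vertical strip, such that $\phi(z)-z$ tends to a real constant uniformly in each strip.

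An *action* of a subgroup $\Gamma\subset\mathbf R$ of rank at least 2 is a homomorphism $t\mapsto F_t\in\mathcal G$ such that $F_t$ has constant $t$. It has *unit* $u>0$ if $F_u=T_u$. The $F_t$ are then lifts of commuting germs under $z\mapsto e^{2\pi iz/u}$. Every action below comes with a specified unit, and we conjugate actions by elements of $\mathcal G$ with constant 0.

An action is *linearizable* if it is conjugate to $t\mapsto T_t$. With unit 1, this means that the germs are linearizable. It suffices to linearize a subgroup of rank 2, since a map commuting with a dense group of translations is a translation.

A *symmetry* is an element of $\mathcal G$ commuting with the action. By Proposition 2 it is determined by its constant $s$, and we denote it by $F_s$. Conjugate actions have the same set of such constants.

The *height* $y_F(s)$ is the infimum of those $y$ for which $F_s$ extends holomorphically to $\mathbf H_y$ with $|F_s-T_s|\le1$. It depends only on $s$ modulo $u$, and Schwarz's lemma gives
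$$|F_s(z)-z-s|\le e^{-2\pi(\operatorname{Im}z-y_F(s))/u}.\tag{1}$$
Put
$$\hat u=u^{2/3},\qquad u^\flat=\exp(-\exp(u^{-1/3})).$$
At distance $\hat u$ above the height, the right side of (1) is less than $\exp(-u^{-1/3})$.

**Lattices.** Until the end of section 5, $\Gamma$ is finitely generated, contains 1, and carries a fixed norm $\|\cdot\|$. Implied constants depend only on these data. Unless stated otherwise, units are smaller than a threshold depending only on these data.

A *lattice* is a direct summand of $\Gamma$. An element $t$ is *$u$-short* if $|t|\le1$ and $\|t\|\le\exp(u^{-1/4})$. A lattice is $u$-short if it has a $u$-short basis. If $F$ has unit $u$, we let $y_F(\Lambda)$ be the largest height of a $u$-short element of $\Lambda$.

We use two facts of linear algebra over **Z**. The lattice spanned over **Q** by independent elements $t_i$ has a triangular basis consisting of combinations $\sum c_it_i$ with $|c_i|\le1$. If boundedly many elements of norm at most $N$ generate $\Lambda$, then every element of $\Lambda$ of norm at most $N$ is a word of length $N^{O(1)}$ in them. Composing such words by means of (1), we get
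$$y_F(\Lambda)\le\max_{s\in S}y_F(s)+2\hat u\tag{2}$$
for every set $S$ of boundedly many generators of norm $\exp(O(u^{-1/4}))$.

**Links.** A conjugacy $\phi$ is a *link above $h$ with precision $\delta$* if $\phi^{\pm1}$ extend to $\{|\operatorname{Re}z|<3\}\cap\mathbf H_h$ and are $\delta$-close to the identity there in the $C^1$ norm. The links constructed below satisfy the same bounds for $|\operatorname{Re}z|<4$, which leaves room to compose them.

Suppose $A$ and $B$ have units at most $\delta$ and are linked above $h$ with precision $O(\delta)$. Then for every symmetry with $|s|\le1$,
$$y_A(s)\le\max(y_B(s),h)+O(\hat\delta).\tag{3}$$
Indeed, above that height $\phi B_s\phi^{-1}$ is defined and close to $T_s$ on a half-strip wider than a period.

We also need an estimate for the Beltrami equation. Let $\mu$ be $t$-periodic, with $|\mu(z)|\le m(\operatorname{Im}z)\le\eta$ for a small $\eta$, and $\int m\le\eta l$. Then there is a quasiconformal solution $f$, commuting with $T_t$ and depending continuously on $\mu$, such that $f-\mathrm{id}\to0$ at $+i\infty$ and
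$$|f-\mathrm{id}|=O(\eta(t+l)).\tag{4}$$
This is the construction of [AB] on $\mathbf C/t\mathbf Z$, with the kernel $t^{-1}(\cot(\pi z/t)+i)$. The Neumann series bounds $\bar\partial f$ in $L^2$ and $L^4$. The equation $\bar\partial f=\mu\,\partial f$ then bounds it in $L^1$, and (4) follows from Hölder's inequality.

**Proposition 3.** *Let $F$ have unit $u$. Let $0<t\le1$, and suppose $F_t$ is holomorphic on $\mathbf H_h$ with $|F_t-T_t|\le t$. Then $F$ is conjugate to an action with unit $t$ by a link above $h+\hat u$ with precision $u$. The link depends continuously on $F_t$.*

**Proof:** Put $\varepsilon=F_t-T_t$. Above $h+\hat u/2$, the quantity $|\varepsilon|/t+|\varepsilon'|$ is at most $\eta=\exp(-u^{-1/3})$, and it decays at the rate $2\pi/u$. The map
$$w+x\mapsto w+x+(x/t)\,\varepsilon(w),\qquad \operatorname{Re}w=0,\quad 0\le x\le t,$$
sends a half-strip onto a fundamental region for $F_t$ and respects the side identifications. Extend its Beltrami coefficient by periodicity, and by zero below, and apply (4).

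This gives a holomorphic map $\phi$ on the fundamental region, within $O(\eta)$ of the identity, with $\phi F_t=T_t\phi$ along its side. Extend $\phi$ by this equation. Reaching $|\operatorname{Re}z|=5$ takes $O(1/t)$ iterates, each with error at most $\eta t$. Cauchy's estimate finishes the proof. $\diamond$

Started high enough, the same construction changes the unit when $u$ is not small.

## 3. Renormalization of a nonlinearizable action.

Fix a nonlinearizable action of $\Gamma$. A *state* is a conjugate $F$ of it whose unit $u$ is $u$-short. By Dirichlet's theorem and Proposition 3, there are states with arbitrarily small units.

Let $\Lambda\ni u$ be a lattice of rank at least 2 with a $u$-short basis $S$, and let $y\ge y_F(\Lambda)$. For $s\in S$, let $k(s)$ be an integer nearest to $s/u$, and put
$$s'=s-k(s)u,\qquad v=\max_{s\in S}|s'|.$$
Then $0<v\le u/2$, and the $s'$ are $(u/2)$-short. Let $Y$ be the least number $\ge y$ such that $|F_v-T_v|\le v/10$ on $\mathbf H_Y$.

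Proposition 3 gives a state $F^+$ with unit $v$, linked to $F$ above $Y+O(\hat u)$ with precision $O(u)$. By (2) and (3), $y_{F^+}(\Lambda)\le Y+C_0\hat u$ for a constant $C_0$. We call this a *step* for $\Lambda$, with *gain* $g=Y-y$. Repeating it with the same basis, and with $Y+C_0\hat u$ as the next value of $y$, gives a *run* of $\Lambda$.

A step with $g\ge\sqrt u$ is an *event*. Events are denoted by $\omega$, and their data carry the subscript $\omega$ when necessary. At an event, (1) gives
$$v\le e^{-g/u}\le\exp(-u^{-1/2}).$$
Extend $k$ linearly to $\Lambda$. Then
$$|t-k(t)u|\le\sqrt v\quad\text{for all }t\in\Lambda\text{ of norm }\exp(O(u^{-1/4})).\tag{5}$$
Hence $k(u)=1$, and $\Lambda=\mathbf Zu\oplus\Lambda_\omega$, where $\Lambda_\omega=\ker k$. The lattice $\Lambda_\omega$ is generated by the $s'$ and is $\sqrt v$-short. A $u$-short element of $\Lambda$ lies in $\Lambda_\omega$ exactly when its modulus is less than $u/2$, and then its modulus is at most $\sqrt v$.

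The next proposition says that a gain forces $\Lambda_\omega$ to extend exponentially far down.

**Proposition 4.** *Let $\omega$ be an event of a lattice of rank at least 3, and put $D_\omega=e^{g/(100u)}$. Then $g\le3u\log\log(1/v)$, and $F^+$ can be chosen so that $y_{F^+}(\Lambda_\omega)\le Y-D_\omega$.*

We always make this choice. Note the consequences
$$\sqrt v\le u^\flat,\qquad 1/u\le\sqrt{D_\omega}\le\log(1/v).\tag{6}$$

**Proof:** Put $X=(F_v-\mathrm{id})/v$. It is $u$-periodic, tends to 1 at $+i\infty$, and $\max|X-1|=1/10$ on the line $\operatorname{Im}z=Y$.

Passing through the link of Proposition 3 and using (1), we see that $F_{s'}$ moves points above $Y+O(\hat u)$ by at most $3v$. Also $|F_{s'}-T_{s'}|\le1$ on $\mathbf H_y$, and $\hat u=o(g)$. The three lines theorem and Cauchy's estimate therefore give
$$|F_t-\mathrm{id}|\le v^{1/2},\quad |F_t'-1|\le v^{1/2}\quad\text{on }\mathbf H_{Y-g/3},\qquad t=v\text{ or }t=s'.\tag{7}$$
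In particular $|X|,|X'|\le v^{-1/2}$ there.

Let $\psi$ solve $\psi'=X\circ\psi$ with $\psi(w)-w\to0$ at $+i\infty$. It commutes with $T_u$. Put $U=\mathbf H_{Y-g/4}$. Consider broken lines $L$ which descend vertically from $+i\infty$ to a point $p$ with $\operatorname{Im}p=Y+O(u)$, and then follow a segment of length $\tau$ at an angle at most $1/4$ from the downward vertical. Call $L$ *admissible* if $\psi$ continues along it with values in $\overline U$.

*(a) If $L$ is admissible and $\tau\ge10$, then $F^+$ can be chosen with $y_{F^+}(\Lambda_\omega)\le Y-\tau/2$.*

By (7), $\psi$ extends to the $v^{2/3}$-neighbourhood of $L$. Its derivative does not vanish, and varies by a factor $1+O(v^{1/6})$ on each disc of that radius centred on $L$. Hence, with local branches of $\psi^{-1}$,
$$\psi^{-1}F_v\psi=T_v+O(v^{3/2}),$$
and the error decays exponentially above $p$.

Apply the construction of Proposition 3 along $L$, and then discard the last unit length of $L$. We obtain $\Phi$ conjugating $\psi^{-1}F_v\psi$ to $T_v$, with $|\Phi-\mathrm{id}|=O(v^{1/2}\tau)$. The functional equation extends $\Phi$ univalently to discs of radius comparable to $v^{2/3}$. By this equation and Koebe's theorem, $\Phi'=1+o(1)$ on the $v^{2/3}/10$-neighbourhood of $L$.

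Let $F^+$ be the conjugate of $F$ by $\Phi\psi^{-1}$. This conjugacy differs from that of Proposition 3 by a map $\kappa$ which commutes with $T_v$ and is univalent on $\mathbf H_{Y+2\hat u}$. By Koebe's theorem it is again a link above $Y+O(\hat u)$.

Fix $s'$, and consider the inequality
$$|F_{s'}\psi(w)-\psi(w)|\le10v|\psi'(w)|.$$
It holds high up on $L$. Suppose it holds down to $w_0\in L$. By (7), it holds with 11 in place of 10 on the $v^{2/3}/10$-neighbourhood of that part of $L$. So $F^+_{s'}$ continues along the image of this part under $\Phi$, moving points by at most $13v$.

By periodicity, $F^+_{s'}$ extends to a half-plane reaching $v^{2/3}/20$ below $\Phi(w_0)$. By Schwarz's lemma it is within $o(v)$ of $T_{s'}$ at $\Phi(w_0)$. Thus the inequality holds at $w_0$ with 2 in place of 10. By continuity it holds along all of $L$, and (a) follows from (2).

The lengths $\tau$ of admissible lines are bounded. Otherwise a normal limit of the maps $\kappa$ would linearize $\Lambda_\omega$, which has rank at least 2.

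*(b) The bound on $g$.*

By the last remark, every trajectory of $-iX$ coming from $+i\infty$ leaves $\overline U$. It therefore crosses each line $\operatorname{Im}z=h$ in $U$. These trajectories are disjoint, they are level curves of $\operatorname{Re}\int dz/X$, and one period of them has transverse measure $u$. Hence either $X$ vanishes on the line, or $\int_0^u|X(x+ih)|^{-1}dx\ge u$. In both cases $\min|X|\le1$ on the line.

In the coordinate $\zeta=e^{2\pi i(z-iY)/u}$, the function $\log^+|X|$ is subharmonic on $|\zeta|<R=e^{\pi g/2u}$. It is at most $M=\frac12\log(1/v)$, and it vanishes somewhere on every circle about 0. Under these hypotheses the Milloux–Schmidt inequality (see [HKN]) gives
$$\log^+|X|\le\frac4\pi M\sqrt{|\zeta|/R}.$$
If $R^{1/4}\ge2\log(1/v)$, then $|X|\le2$ for $|\zeta|\le\sqrt R$. Schwarz's lemma then gives $|X-1|<1/10$ on $|\zeta|=1$, which is false. So $R^{1/4}<2\log(1/v)$, which proves the bound on $g$.

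*(c) A long admissible line.*

Let $\mathbf H_h$ be the largest half-plane to which $\psi$ extends with values in $U$. By uniqueness for the differential equation, $\psi$ is injective modulo $u$ on its closure. The definition of $Y$ and Koebe's theorem give $h=Y+O(u)$. By maximality, $\psi(w_0)\in\partial U$ for some $w_0$ with $\operatorname{Im}w_0=h$.

Put $p=w_0+u/2+iu$, and consider the rays
$$\gamma_\theta(r)=\psi(p+re^{i\theta}),\qquad|\theta+\pi/2|\le1/4,$$
each followed until it first meets $\partial U$. Let $\tau$ be the supremum of these times.

A ray which has left $\psi(\mathbf H_h)$ cannot return, because $e^{i\theta}X$ points outward along the boundary. So no ray crosses the curves $\psi(w_0+nu+i[0,\infty))$, $n\in\mathbf Z$, and all the rays lie in one fundamental domain for $T_u$.

The rays are disjoint for $r>0$. If two of them met, they would bound a Jordan domain in $U$. The intermediate rays enter this domain, because the upward ray from $\psi(p)$ lies outside it, and they must leave it. Bisecting repeatedly, we get pairs of meeting rays whose angles tend to a common limit, with meeting times in $[u,\tau]$. The limiting ray is not periodic, so the two times have the same limit. This contradicts the local injectivity of $\psi$.

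For $r\ge u/2$ the rays lie in a region of area at most $ug/3$, and each has length at least $g/5$. Applying the Cauchy–Schwarz inequality to each ray and integrating in $\theta$, we get
$$\tfrac12(g/5)^2\le\log(2\tau/u)\cdot ug/3.$$
Thus $\tau\ge e^{g/(20u)}$, and (a) completes the proof. $\diamond$

We shall need to compare different ways of renormalizing. Fix a state $F$ with unit $u_0$, a $u_0$-short lattice $\Lambda$, and $y_0\ge y_F(\Lambda)$. A *path* from $F$ is a finite succession of steps, each for some sublattice of $\Lambda$. Its *altitude* is the maximum of $y_0$ and of the numbers $Y$ of its steps. We require the value $y$ of each step to be at most the altitude so far plus $C_0\hat u$, where $u$ is the unit at which the preceding step began. For the first step we require $y\le y_0$.

**Proposition 5.** *(i) If two paths from $F$ end with units $b_1\le b_2$ and have altitudes $h_1,h_2$, then $h_2\le h_1+O(\hat u_0)$.*

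*(ii) In every run, the sum of the gains of the events is infinite.*

**Proof:** (i) The final state $F^1$ of the first path is linked to $F$ above $h_1+O(\hat u_0)$, and $y_{F^1}(\Lambda)\le h_1+O(\hat u_0)$.

Let the $n$-th step of the second path have data $u_n,v_n,Y_n$. Since $v_n\ge b_1$ and $v_n$ is $b_1$-short, (1) gives $|F^1_{v_n}-T_{v_n}|\le v_n/100$ above $h_1+O(\hat u_0)$. The composite link from the state of this step to $F^1$ has derivative within $1/100$ of 1. Transporting the estimate through it gives
$$Y_n\le\max\Big(h_1+O(\hat u_0),\ \max_{j<n}\big(Y_j+O(\hat u_j)\big)\Big).$$
The units decrease geometrically, so (i) follows by induction.

(ii) If the sum were finite, the altitude would be bounded, because the other gains and the errors are summable. The composite links would then converge on a fixed half-strip. The units tend to 0 and the heights stay bounded, so by (1) the limit conjugates $F_t$ to $T_t$ for each short $t\in\Lambda$. It therefore commutes with $T_{u_0}$ and linearizes the action, a contradiction. $\diamond$

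## 4. Two surgeries.

We now pass from small units to larger ones. In this section $B$ is any action, possibly of a group larger than $\Gamma$. Each surgery is performed at a height called its *cut*. We describe it with cut 0; other cuts are obtained by vertical translation.

**Proposition 6.** *Let $B$ have unit $v\le\exp(-u^{-1/3})$, and suppose $y_B(u)\le-u$. There are two constructions, of types I and II, of an action $A$ with unit $u$ which is linked to $B$ above $\hat u$ with precision $u$. The link depends continuously on $B_u$, and the following hold.*

*(i) In type I, $y_A(v)\le-\frac u{20}\log(1/v)$.*

*(ii) In type II, if $1/u\le r\le v^{-1/3}$, $|s|\le e^{-2r}$ and $y_B(s)\le-r$, then $y_A(s)\le-\frac u7\log r$.*

*(iii) If a symmetry satisfies $y_A(s)\le-u^{0.6}$, then there is $s'\equiv s\pmod u$ with $|s'|\le u$, such that $B_{s'}=T_{s'}$ in type I and $y_B(s')\le-2$ in type II.*

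**Proof:** On the disc $|\xi|<R=v^{-1/2}$, put $Z(\xi)=\xi/(1+\xi)$ in type I and $Z(\xi)=1-e^{-\xi}$ in type II. The multivalued function $w=\frac u{2\pi i}\log Z$ is the time coordinate of the vector field
$$V=\frac{2\pi i}u\,\xi(1+\xi)\quad\text{(type I)},\qquad V=\frac{2\pi i}u\,(e^\xi-1)\quad\text{(type II)}.$$

Slit the disc along $Z^{-1}([0,1))$. These slits are horizontal segments running from the zeros of $Z$ to the boundary. In type I, slit also along $\xi\le-1$. Then $w$ is single valued, and we take $0<\operatorname{Re}w<u$ near $\xi=0$. The two sides of a slit issuing from a zero of $Z$ are sent into half-lines $ju+i\mathbf R_+$ and $(j+1)u+i\mathbf R_+$, and they are identified by $T_u$.

We replace this identification by $B_u$. Next to the second side, write $w=(j+1)u+x+iy$ with $x\le0$. Let $\chi$ be a fixed smooth function of $x/\min(y,u)$, equal to 1 near 0 and to 0 below $-1/2$. Replace $w$ by
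$$\tilde w=w+\chi\cdot\big(B_u(w-u)-w\big).$$
The continuations of $\tilde w$ define a new complex structure, with transition map $B_u$ across these slits. Across the extra slit of type I, the transition remains $T_u$.

On the disc we have $|Z-1|\ge e^{-R}$, so the gradient of $\chi$ in the coordinate $w$ is $O(e^R/u)$. By (1), $|B_u-T_u|\le e^{-2\pi(y+u)/v}$. Since $R=o(u/v)$, the Beltrami coefficient is at most $e^{-u/v}\min(1,|\xi|)$.

Extend this coefficient by zero, and straighten it by (4) in the coordinate $z=\frac u{2\pi i}\log\xi$. This changes $\xi$ by a relative amount at most $e^{-u/2v}$, which is negligible in what follows. We keep the names $\xi,z$ for the straightened coordinates.

Near $\xi=0$, the map $\phi:\tilde w\mapsto z$ conjugates $B_u$ to $T_u$. Since $Z(\xi)=\xi+O(\xi^2)$, it extends by this equation to a link as stated. Let $A=\phi B\phi^{-1}$.

For small $s$, we continue $A_s$ by declaring it equal to $B_s$ in every chart $\tilde w$. This is consistent across the slits because $B_s$ commutes with $B_u$. In type I we use only $s=v$, and $B_v=T_v$ also commutes with $T_u$. The zeros of $V$ are removable singularities. The continuation is valid wherever $B_s$ is defined and the flow of $V$, for times comparable to the displacement of $B_s$, moves $\xi$ by a small relative amount.

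In type I, on $|\xi|<v^{-1/3}$, this relative amount is $O(v^{2/3}/u)$. This gives (i).

In type II, on $|\xi|<r$, we have $\operatorname{Im}w\ge-ur$, so $B_s$ moves points by at most $2e^{-2r}$. The relative amount is $O(e^{-r}/u)$, so $A_s$ extends to $|\xi|<r/2$. This gives (ii).

For (iii), let $\sigma$ be the map induced by $A_s$ in the coordinate $\xi$, and put $\epsilon=\exp(-u^{-0.4})$. By (1),
$$\sigma(\xi)=\lambda\xi(1+O(\epsilon))\quad\text{for }|\xi|\le u^{-3}.$$
Thus $\sigma(\xi)=\lambda\xi+b\xi^2+\cdots$ with $b=O(\epsilon)$. In both types, $A_v$ agrees on $|\xi|\le1/2$ with the time $v$ map of $V$, up to an error at most $v^2$. So it has the form $\nu\xi+a\xi^2+\cdots$, with $|a|\asymp|\nu-1|\asymp v/u$. Commutation gives
$$a\lambda(\lambda-1)=b\nu(\nu-1),$$
and hence $\lambda=1+O(\epsilon)$. Let $s'$ be the representative of $s$ modulo $u$ nearest to 0.

On the half-strip $|\operatorname{Re}w-u/2|<u/4$, $\operatorname{Im}w>-3$, we have $|\xi|=O(1/u)$. There $\sigma$ moves points by $o(u)$ in the chart $\tilde w$, except possibly near $\xi=-1$ in type I. So in type II, $B_{s'}$ continues to this half-strip. The half-strip is wider than $v$, and periodicity gives $y_B(s')\le-2$.

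In type I, the lower end of the strip corresponds to the only fixed point of $A_v$ near $\xi=-1$. The map $\sigma$ commutes with $A_v$, so it fixes this point, and its derivative there is $1+O(\epsilon)$. As $\tilde w$ has a logarithmic singularity at this point, $\sigma$ moves points by $o(u)$ along the whole strip. Hence $B_{s'}-\mathrm{id}$ is entire and bounded, so $B_{s'}=T_{s'}$. $\diamond$

An *operation of type II* is simply the surgery of type II. An *operation of type I* is specified by rationally independent numbers $u,v_0$, and it has three stages, described here for the cut $2u$.

1. Change the unit to $v_0$ by Proposition 3.
2. Conjugate by $z+cv_0^2e^{2\pi iz/v_0}$, with $c\in\{0,1\}$. Taking $c=1$ adds $v_0^2(e^{2\pi iu/v_0}-1)\ne0$ to the first Fourier coefficient of $B_u-T_u$. Choose $c$ so that this coefficient has at least half that modulus.
3. Perform the surgery of type I.

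After the second stage, the only translations commuting with $B_u$ are the multiples of $T_{v_0}$. So for an operation of type I with cut $Y$, Proposition 6(iii) gives
$$y_A(s)\le Y-u^{0.6}\quad\Longrightarrow\quad s\in\mathbf Zu+\mathbf Zv_0.\tag{8}$$

## 5. Plans.

Let $b<a$ be small, and let $\Lambda$ be an $a$-short lattice. A *plan for $\Lambda$ with gain $G$, between the scales $a$ and $b$*, is a finite sequence of operations with the following properties. Its units are at most $a$, its cuts are at most $O(\hat a)$, and its first cut is positive. It applies to every action $B$ with unit at most $b$ and $y_B(\Lambda)\le0$, and it produces an action $A$ with $y_A(\Lambda)\le-G$.

There are two variants, which may be combined.

- A plan with *debt* $(\Lambda',D)$ is only required to work when also $y_B(\Lambda')\le-D$.
- A plan with *passengers* $P$ is only required to work when also $y_B(P)\le-1/b$. It must then give $y_A(P)\le-G-1/a$.

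We say that an $a$-short lattice is *$b$-tiny* if it has an $a$-short basis whose elements have modulus at most $e^{-1/b}$. By (3), every plan satisfies
$$y_A(s)\le\max(y_B(s),0)+O(\hat a)\qquad(|s|\le1).\tag{9}$$

Plans can be combined in two ways.

*Concatenation.* Take plans for $\Lambda$ without debt, with the same passengers, whose ranges of scales do not overlap. Apply the one at the smallest scales first, and translate each subsequent one downward by the gain already made. The gains add.

*Payment.* Suppose a plan between $a$ and $b$ has debt $(\Lambda',D)$ and gain $G$, with $\hat b=o(G)$. Precede it by a plan for $\Lambda'$ with gain at least $D$, at scales at most $b$, with the same passengers and no debt. By (9) and (2), the original plan then applies after an upward translation by $O(\hat b)$. The result is a plan without debt, with gain $G/2$.

There are two basic plans.

**(P1)** *An event $\omega$ of $\Lambda$ gives a plan with gain $g/2000$ between $u$ and $b=\sqrt v$. Its debt is $(\Lambda_\omega,\sqrt{D_\omega})$, and there is no debt if $\Lambda$ has rank 2. Any $u$-short, $b$-tiny lattice $P\subset\Lambda_\omega$ can be taken as passengers.*

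We use a single operation with unit $u$ and cut $2u$. In rank 2 it is of type I, with $v_0$ the positive generator of $\Lambda_\omega$. Here $v^2\le v_0\le v$, so Proposition 3 applies by (1), and $P=0$. The gain follows from Proposition 6(i), the inequality $g\le u\log(1/v)$, and (2).

In higher rank the operation is of type II. Apply Proposition 6(ii) to the $s'$ with $r=\sqrt{D_\omega}$, and to a basis of $P$ with $r=\sqrt{D_\omega}\exp(8u^{-2})$. The hypotheses hold by (6), and the conclusions follow from (2).

**(P2)** *Let $\omega$ be an event, and let $P\ne0$ be a $u_\omega$-short lattice of corank one in $\Lambda_\omega$. Write $\Lambda_\omega=\mathbf Zu_*\oplus P$, with $u_*>0$ of norm $\exp(O(u_\omega^{-1/4}))$. If $P$ is $u_*^\flat$-tiny, there is a plan for $\Lambda_\omega$ with gain $\sqrt{D_\omega}$, passengers $P$ and no debt, between $\sqrt{v_\omega}$ and $u_*^\flat$.*

Indeed $u_*\le\sqrt{v_\omega}$ by (5). Use one operation of type II with unit $u_*$ and cut $2u_*$, and take $r=\exp(15u_*^{-2})$. It gives $y_A(P)\le-2/u_*$ and $y_A(\Lambda_\omega)\le-1/u_*$, which suffices by (6).

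The events of a run cannot all be used, because the debt of one may still be unpaid when the next occurs. The following proposition shows that a fixed proportion of their gain can be used.

**Proposition 7.** *For each $m\ge1$ there is $c_m>0$ with the following property. Let $E$ be a finite string of consecutive events in a run of $\Lambda$, with total gain $G$ and first unit $a$. Let $P$ be an $a$-short lattice of corank $m$ in $\Lambda$, contained in $\Lambda_\omega$ for every $\omega\in E$.*

*Then for some $\omega\in E$ there is a plan for $\Lambda$ with gain $c_mG$, between $a$ and $b=\sqrt{v_\omega}$, with debt $(\Lambda_\omega,\sqrt{D_\omega})$. Any $a$-short, $b$-tiny lattice $P_0\subset P$ can be taken as passengers. If $\Lambda$ has rank 2, there is no debt and all the operations are of type I.*

**Proof:** We use induction on $m$. If $m=1$, then $P=\Lambda_\omega$ for all $\omega\in E$. The number $v_\omega\in P$ is short at every later event and is at least its unit, so by (5) $E$ has only one event. Now use (P1).

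Let $m\ge2$. For $x\le a$, let $\beta(x)$ be the least modulus of an $(x/2)$-short element of $\Lambda\setminus P$. This is a nondecreasing function of $x$. If $\omega$ is an event of any sublattice of $\Lambda$, with $u_\omega\le a$ and $\Lambda_\omega\not\subset P$, then some $s'$ lies outside $P$. Therefore
$$v_\omega\ge\beta(u_\omega).\tag{10}$$

We divide $E$ into consecutive *epochs* $E_0,\dots,E_n$, and write $a_j$ for the first unit of $E_j$. Put
$$K=2m,\qquad\delta_j=a_{\max(j-K,0)}^{\,0.6}.$$
The epoch $E_j$ begins with the longest string of remaining events whose total gain is less than $\delta_j$. If any events remain, it ends with a *block*. This consists of the next event, of unit $x$ say, and all later events of $E$ with unit greater than $\beta(x)$.

For $j<n$, the gain of $E_j$ is at least $\delta_j$, and $a_{j+1}\le\beta(a_j)$. Since $\sum\delta_j=O(a^{0.6})$ and $G\ge\sqrt a$, the blocks have total gain at least $G/2$.

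*A plan for each block.* Let the block begin at the unit $x$, and let $t\in\Lambda\setminus P$ realize $\beta(x)$. At each event $\omega$ of the block other than the first and the last, $t$ is short and $|t|<u_\omega/2$. Hence $t\in\Lambda_\omega$. The lattice spanned over **Q** by $P$ and $t$ is short at these events and has corank $m-1$, so the induction hypothesis applies to them. The first and last events are covered by (P1).

Take whichever of these three parts has the largest gain. We get a plan with a fixed proportion of the gain of the block, whose debt is attached to an event $\omega_0$ of the block.

*Paying its debt.* Suppose the block lies in $E_j$ with $j+K\le n$. We claim that the debt can be paid at scales at least $a_{j+K}$, with $P$ as passengers. In rank 2 there is nothing to pay, so assume the rank is at least 3. Applying (5) and (6) at the last event of $E$ shows that $P$ is $a_{j+K}$-tiny.

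We construct events $\omega_1,\dots,\omega_{m-2}$ such that $P$ has corank $m-1-i$ in $\Lambda_{\omega_i}$ and
$$v_{\omega_i}\ge a_{j+1+2i}.\tag{11}$$
Both statements hold for $i=0$.

Given $\omega_i$ with $i<m-2$, start a run of $\Lambda_{\omega_i}$ from the state following $\omega_i$, with $y=Y_{\omega_i}-D_{\omega_i}$. This is allowed by Proposition 4. Let $E'$ be the shortest initial string of its events with total gain at least $D_{\omega_i}/2$. It exists by Proposition 5(ii). Let $x$ be the unit of its last event, and put $l=j+1+2i$. We show that $x>a_{l+1}$.

Consider paths from the state following $\omega_0$, with $y_0=Y_{\omega_0}+C_0\hat u_{\omega_0}$. One such path follows the runs constructed so far to the end of $\omega_i$; let $h$ be its altitude. Continuing it until the last event of $E'$ is about to begin does not change the altitude, since the added steps stay below $Y_{\omega_i}$.

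Compare these two paths with the original run of $\Lambda$, using Proposition 5(i). By (11), the altitude of the original run at the unit $a_l$ is at least $h-O(\hat a_j)$. If $x\le a_{l+1}$, its altitude at the unit $a_{l+1}$ is at most $h+O(\hat a_j)$. But between these two units it rises by at least $\delta_l\ge a_j^{0.6}$, a contradiction.

So all events of $E'$ have units greater than $a_{l+1}$, and by (5) their lattices $\Lambda_\omega$ contain $P$. The induction hypothesis applies to $E'$ and $P$. It gives an event $\omega_{i+1}$ and a plan for $\Lambda_{\omega_i}$ with passengers $P$, whose gain is a fixed proportion of $D_{\omega_i}$. By (10),
$$v_{\omega_{i+1}}\ge\beta(a_{l+1})\ge a_{l+2},$$
which is (11) for $i+1$.

At the end, $P$ has corank one in $\Lambda_{\omega_{m-2}}$. If $P=0$, the last plan is for a lattice of rank 2 and has no debt. Otherwise we pay its debt by (P2). There $u_*\ge\beta(v_{\omega_{m-2}})\ge a_{j+K-2}$, so $u_*^\flat\ge a_{j+K}$ by (6).

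Now make the payments in reverse order. Each plan for $\Lambda_{\omega_i}$ keeps a gain larger than $\sqrt{D_{\omega_i}}$, since $D_{\omega_i}$ is large. We obtain a plan for $\Lambda$ between $a_j$ and $a_{j+K}$, with passengers $P$, no debt, and a fixed proportion of the gain of the block. This proves the claim.

*Selection.* Sort the blocks into at most $2K$ classes. Each block with $j>n-K$ forms a class by itself, and the others are grouped according to $j$ modulo $K$. One class has gain at least $G/4K$.

If it is one of the last blocks, use the plan of that block, with its debt. Otherwise concatenate the plans of the class, after paying their debts, and let $\omega$ be the last event of $E$. If $P\neq0$, the concatenation requires $y_B(P)\le-1/a_{j+K}$, where $j$ is the largest index in the class. This follows from the debt $(\Lambda_\omega,\sqrt{D_\omega})$, because $P\subset\Lambda_\omega$ and
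$$\sqrt{D_\omega}\ge1/u_\omega\ge1/a_{j+K}.$$
The conclusion for the passengers $P$ implies the conclusion for every $P_0\subset P$. $\diamond$

**Proposition 8.** *If $\Gamma$ has a nonlinearizable action, then at arbitrarily small scales there are plans for $\Gamma$ with gain 4, without debt or passengers, whose first operation is of type I.*

**Proof:** Start a run of $\Gamma$ at a small unit. By Proposition 5(ii), it has strings of events with arbitrarily large gain. Apply Proposition 7 with $P=0$. Pay the debt as in the preceding proof, applying Proposition 7 to runs of lattices of decreasing rank; no bound on the scales is needed now. The process ends with a plan for a lattice of rank 2. This plan is applied first, and its operations are of type I. $\diamond$

## 6. Maximal abelian subgroups with countable rotation group.

**Proof of Theorem 1:** A set of rationals with common denominator $n$ is not linearizing, by the germs in Proposition 2(ii). If a rotation group other than **C/Z** contains an irrational, the corresponding germ is nonlinearizable by Proposition 2(i). So such a group contains no linearizing set. Injectivity of $\rho$ for infinite $H$ follows from Proposition 2(ii), since a nontrivial germ in the kernel has infinite order.

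Conversely, suppose $H$ contains no linearizing set. Finite groups are realized by Proposition 2(ii), and infinite torsion groups by [Bi1]. So assume that $H$ contains an irrational.

Write its preimage in **R** as an increasing union $\Gamma_\infty=\bigcup\Gamma_n$ of finitely generated groups of rank at least 2 containing 1. By hypothesis and Proposition 2(i), each $\Gamma_n$ has a nonlinearizable action.

Using Proposition 8, choose plans $\Pi_n$ for $\Gamma_n$ with gain 4, between scales $a_n$ and $b_n$, where $a_{n+1}\le b_n$. Translate $\Pi_n$ upward by $3n$. We take the $a_n$ so small that:

- a fixed basis of $\Gamma_n$ is $a_{n+1}$-short in $\Gamma_{n+1}$;
- the cuts of $\Pi_n$ are at most $3n+1/10$;
- the errors in (3), together with the numbers $2u^{0.6}$, summed over all operations of all the plans, are less than $1/10$.

The output of $\Pi_{n+1}$ satisfies $y(\Gamma_{n+1})\le3n-1$, and hence $y(\Gamma_n)\le3n$. So $\Pi_n$ applies to it.

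For each $N$, start with the action of $\Gamma_\infty$ by translations, with a unit at most $b_N$, and apply $\Pi_N,\dots,\Pi_1$. Fix an operation and an element $t\in\Gamma_\infty$ with $|t|\le1$. By (3), the height of $t$ in the input of that operation is bounded independently of $N$.

Pass to a diagonal subsequence along which all these maps converge and all the choices of $c$ stabilize. The operations are continuous. We thus obtain actions $A^0,A^1,\dots$ of $\Gamma_\infty$, each obtained from the next by the corresponding operation. In particular they are all conjugate.

We claim that every symmetry $A^0_s$ has $s\in\Gamma_\infty$. We may assume $|s|\le1$. By (3), for large $n$ the height of $s$ in the output of $\Pi_n$ is at most $3n-2$.

Go backward through the operations of $\Pi_n$. Suppose the current operation has unit $u$ and cut $Y$, and that $s$ has height at most $h$ in its output. There are three cases.

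- If $h>Y-u^{0.6}$, then by (3) the height of $s$ in the input is at most $h+2u^{0.6}$.
- If $h\le Y-u^{0.6}$ and the operation is of type II, Proposition 6(iii) applies. After changing $s$ by an element of $\Gamma_n$, its height in the input is at most $Y-2\le3n-1.9$.
- If $h\le Y-u^{0.6}$ and the operation is of type I, then $s\in\Gamma_n$ by (8).

Until the third case occurs, the height stays below $3n-1$. The last operation we reach is of type I and has cut above $3n$. So the third case does occur, and the claim is proved.

Finally, change the unit of $A^0$ to 1 by Proposition 3. The action descends to an abelian group $\hat H$ of germs with $\rho(\hat H)=H$. Take $f\in\hat H$ with irrational rotation number.

Since Cent$(f)$ is abelian, each of its elements with real rotation number lifts to a symmetry, and so belongs to $\hat H$. As $H\neq\mathbf R/\mathbf Z$, Proposition 2(i) shows that $f$ is nonlinearizable and that all rotation numbers in Cent$(f)$ are real. Hence $\hat H=\mathrm{Cent}(f)$, which is maximal abelian. $\diamond$

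We conclude by collecting what this says about countable rotation groups.

**Theorem 9.** *Let $H$ be a countable subgroup of **R/Z**.*

*(i) If $H$ is a torsion group, it is a rotation group.*

*(ii) If $H$ has rank one and $\alpha\in H$ is irrational, then $H$ is a rotation group if and only if $\alpha$ is not a Brjuno number.*

*(iii) In any rank, $H$ is a rotation group if and only if all its finitely generated subgroups are. This holds whenever $H$ is contained in a rotation group other than **C/Z**.*

**Proof:** Parts (i) and (iii) follow from Theorem 1 and the first paragraph of its proof. In (ii), a Brjuno number is linearizing by [Br].

If $\alpha$ is not a Brjuno number, [Yo] gives a nonlinearizable action $F$ of $\mathbf Z+\mathbf Z\alpha$ with unit 1. The maps $z\mapsto F_t(Nz)/N$ form a nonlinearizable action of $\frac1N(\mathbf Z+\mathbf Z\alpha)$ in which 1 acts by translation. Every finite subset of $H$ lifts to such a group, so $H$ contains no linearizing set. $\diamond$

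For example, for every non-Brjuno irrational $\alpha$, the group $(\mathbf Q+\mathbf Q\alpha)/\mathbf Z$ and each of its subgroups is a rotation group.
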